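\documentclass{amsart}
\usepackage{amssymb,fullpage,enumerate}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Qpb}{\overline{\QQ}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hf}{H^1_{\mathrm{f}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}

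\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\begin{document}

\title{Selmer groups of Asai representations beyond the critical range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the rank part of the Bloch--Kato conjecture for the Asai representation of a non-CM Hilbert newform of non-parallel weight over a real quadratic field, at every integer outside an explicit set of at most eight. This includes non-critical integers, where the $L$-function vanishes to order one or two. No regulator or $p$-adic $L$-value is assumed to be non-zero, and there is no ordinarity or residual hypothesis: for trivial nebentype, $p$ may be any odd prime different from the discriminant. The result follows from a vanishing theorem for Asai representations of $\GL_n$, which we prove by deforming a hypothetical Selmer class into the automorphic spectrum of a definite unitary group.
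\end{abstract}

\maketitle

\section{Introduction}

\subsection{Aims of the paper}

Let $F$ be a real quadratic field, and $\cF$ a Hilbert newform over $F$ of weight $(k_1+2,k_2+2)$, with $k_1\ge k_2\ge 0$ of the same parity. We write $M$ for its $p$-adic Asai representation, normalised as in \cite{LLZ,LSZ}, so that the Hodge filtration jumps at $0$, $k_2+1$, $k_1+1$ and $k_1+k_2+2$.

The conjecture of Bloch and Kato \cite{BK} predicts the dimension of $\Hf(\QQ,M^*(1-s))$ for every integer $s$. The Asai--Flach classes of \cite{LLZ}, which occur at the non-critical twists $1\le s\le k_2+1$, were built to attack this conjecture. They bound a Selmer group only when they are non-zero, and this is the reason for the regulator computations of Loeffler, Skinner and Zerbes \cite{LSZ}. At a given non-critical twist there is no general method for proving such non-vanishing. Our aim is to determine the Selmer groups without it.

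\subsection{Statement of results}

\begin{theorem}\label{thmA}
Suppose that $k_1>k_2$ and that $\cF$ is not of CM type. Let $\nu$ be the restriction to $\QQ$ of the nebentype of $\cF$. Let $p$ be an odd prime such that $F$ is not contained in the field cut out by $\nu$ and the mod $p$ cyclotomic character. Put
\[ \cE=\left\{0,\ k_2+1,\ \tfrac{k_1-k_2}{2},\ \tfrac{k_2-k_1}{2}\right\}. \]
If $s$ is an integer, and neither $s$ nor $k_1+k_2+3-s$ lies in $\cE$, then
\[
\dim \Hf(\QQ,M^*(1-s))=\ord_{z=s}L(M,z)=
\begin{cases}
2& \text{if } s\le 0,\\ 1&\text{if } 1\le s\le k_2+1,\\ 0&\text{if } s\ge k_2+2.
\end{cases}
\]
In particular, for $0\le j<k_2$ with $j+1\ne\frac{k_1-k_2}{2}$, the Selmer group $\Hf(\QQ,M^*(-j))$ at the $j$-th Asai--Flach twist is one-dimensional.
\end{theorem}

If $\nu=1$, the condition on $F$ says that its discriminant is not $p$. Otherwise $p$ may be split, inert or ramified, and the local components of $\cF$ above $p$ and the residual representation are arbitrary.

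We deduce this from a result in any rank. Let $F/F_0$ be a quadratic extension of totally real fields. Let $\rho$ be the $p$-adic representation of $G_F$ attached to a regular algebraic, cuspidal, polarisable automorphic representation of $\GL_{n_0}/F$ \cite[\S 2.1]{BLGGT}. It is pure of some weight $w$, and $\rho\cong\rho^*\otimes\mu$ for a character $\mu$ with the same sign at every real place. Let $\As(\rho)$ be its tensor induction to $G_{F_0}$, of dimension $n_0^2$, and put $U=\As(\rho)(w)$, which has weight $0$. The transfer of $\mu$ to $G_{F_0}$ is $\eps^{-2w}\nu$, where $\eps$ is the cyclotomic character and $\nu$ is totally even of finite order. Let $F_\infty/F_0$ be the extension cut out by $\eps$ and $\nu$.

\begin{theorem}\label{thmB}
Suppose that $p$ is odd, and that
\begin{enumerate}[(i)]
\item $F\not\subset F_\infty$, and $\rho$ is absolutely irreducible on $G_{FF_\infty}$;
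\item $\Ind_F^{F_0}\rho$ has distinct Hodge--Tate weights at each embedding of $F_0$.
\end{enumerate}
Let $m\ge 0$ be an integer which is not the difference of two distinct Hodge--Tate weights of $\Ind_F^{F_0}\rho$ at the same embedding. Then
\[ \Hf(F_0,U(-m))=0. \]
\end{theorem}

We do not prove that the Asai--Flach classes are non-zero. Nor do we treat parallel weights or the excluded twists, where the method would require automorphic forms of irregular weight.

\subsection{Outline of the proof}

Let $m>0$. A non-zero Selmer class gives a non-split extension $x_y$ whose semisimplification $x$ is conjugate self-dual and Hodge--Tate regular, but is not pure. Such an $x$ cannot come from a definite unitary group. We obtain a contradiction by showing that it does.

After allowing ramification at limits of Taylor--Wiles primes, $x_y$ has irreducible deformations. We construct a second extension $x_{y'}$ with the same semisimplification, ramified at other auxiliary primes, which deforms to an irreducible automorphic representation. A connectedness theorem, applied at $x_y$ and at $x_{y'}$, carries automorphy from the deformations of $x_{y'}$ to those of $x_y$. Finally we remove all the auxiliary primes from the level.

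\subsection{Relations to other work}

The closest result is that of Grossi, Loeffler and Zerbes \cite{GLZ}. They prove the conjecture for $M$ at every critical twist, together with one divisibility in the main conjecture. Their hypotheses include that $p$ splits, that $\cF$ is unramified and ordinary above $p$, and that the Galois image is large. At a given non-critical twist, their bound depends on a $p$-adic $L$-value which is not known to be non-zero.

Adjoint Selmer groups, which have weight $0$, were treated by patching in \cite{All,NT,Tho,ACHTW}. The case $m=0$ of Theorem \ref{thmB} follows quickly from Thorne's theorem \cite{Tho}; the new case is $m>0$. We also use his Taylor--Wiles conditions, in which inertia is scalar on generalised eigenspaces of Frobenius.

Several other ideas are borrowed. Bounding the reducible locus and applying a connectedness theorem is the strategy of Skinner and Wiles \cite{SW}, and Dotto and Thorne \cite{DT} carry it out for patched Galois groups in rank two. Patching with ultrafilters is due to Scholze \cite{Sch}, and was adapted to non-maximal primes by Pan \cite{Pan}. Ultraprimes and their cohomology are due to Sweeting \cite{Swe}. The family in \S\ref{s:family} is built by Ramakrishna's method (cf.~\cite{HR}), and tensoring with an induced representation is a device of Harris \cite{Har}.

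\section{Preliminaries on ultraprimes}

\subsection{Conventions}

The prime $p$ is odd. Coefficients lie in a finite extension $L/\QQ_p$, enlarged whenever convenient, with integers $\cO$, uniformiser $\varpi$ and residue field $k$. The character $\eps$ has Hodge--Tate weight $1$ and weight $-2$, and $\omega$ is its Teichm\"uller part. We write $c$ for a complex conjugation and $h^i$ for $\dim H^i$.

For a CM field $E$ with maximal real subfield $E^+$, conjugate self-dual representations of $G_E$ are viewed as homomorphisms from $G_{E^+}$ to the group $\cG_n$ of \cite[\S 2.1]{CHT}. For us $n$ is even and the multiplier is always $\eps^{1-n}$. Thus the duality pairing is symmetric, and $c$ acts on the adjoint representation $\mathfrak{gl}_n$ by minus the transpose.

\subsection{The limit Galois group}

Fix a non-principal ultrafilter on the positive integers $N$. Limits, ultraproducts and the phrase ``for most $N$'' refer to it. An \emph{ultraprime} of a number field $F'$ is a sequence $q=(q_N)$ of primes with norms tending to infinity, up to equality for most $N$. Its \emph{norm} is the limit of these norms in $\ZZ_p^\times$. A finite set $Q$ of ultraprimes gives sets $Q_N$ of primes.

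A sequence of continuous homomorphisms from $G_{F'}$ to a fixed finite group has a limit, which is a homomorphism on $\prod_N G_{F'}$. Let $\Gamma_{F'}$ be the completion of this product with respect to all such limits. Continuous homomorphisms from $\Gamma_{F'}$ to a finite group are then the same as such sequences, up to equality for most $N$. Constant sequences give a surjection $\Gamma_{F'}\to G_{F'}$, and the usual decomposition groups map diagonally to $\Gamma_{F'}$.

A representation of $\Gamma_{F'}$ is \emph{unramified outside $S\cup Q$} if each finite quotient is given by a sequence unramified outside $S\cup Q_N$ (and infinity). An ultraprime $q$ gives elements $\phi_q,\sigma_q\in\Gamma_{F'}$, coming from Frobenius lifts and lifts of generators of tame inertia. Our residual representations will be unramified at $q$. The restriction of a lift to $q$ is then described by the images $\Phi_q,\Sigma_q$ of these two elements, subject to $\Phi_q\Sigma_q\Phi_q^{-1}=\Sigma_q^{\eps(\phi_q)}$.

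\begin{lemma}\label{cheb}
Let $f$ be a continuous homomorphism from $\Gamma_{F'}$ to a second countable profinite group, and let $\gamma\in\Gamma_{F'}$. There is an ultraprime $q$, outside any given finite set, at which $f$ is unramified and $f(\phi_q)=f(\gamma)$ for a suitable choice of $\phi_q$.
\end{lemma}

\begin{proof}
Write the image as $\varprojlim\Delta_j$, with the $j$-th quotient given by a sequence $(f_{j,N})_N$. Let $j(N)$ be the largest $j\le N$ such that $f_{1,N},\dots,f_{j,N}$ are surjective and compatible. Then $j(N)\to\infty$, and we apply Chebotarev's theorem to $f_{j(N),N}$.
\end{proof}

New ultraprimes will always be chosen distinct from all those already used in the argument.

\subsection{Selmer groups and obstructions}\label{s:PT}

Fix finite sets $S$ of primes, containing those above $p$, and $Q$ of ultraprimes. Let $X$ be a finite $p$-primary $\Gamma_{F'}$-module, unramified outside $S\cup Q$, whose composition factors come from $G_{F',S}$. As in \cite[\S 2]{Swe}, let $H^i(X)$ be the ultraproduct of the groups $H^i(G_{F',S\cup Q_N},X)$, and define local groups $H^i(v,X)$ for $v\in S\cup Q$ in the same way. In degrees $0$ and $1$ this is the continuous cohomology of $\Gamma_{F'}$ with restricted ramification.

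By d\'evissage and the Euler characteristic formula, the groups in each ultraproduct have bounded order. So the ultraproducts are finite, and local duality, the Poitou--Tate sequence and the Euler characteristic formulae hold for them. They pass to $\cO$-lattices by inverse limits, which are exact for finite groups, and then to $L$-vector spaces. We need two of their usual consequences (cf.~\cite[\S\S 2.2--2.3]{CHT}). Let $\cL=(\cL_v)_{v\in S\cup Q}$ be a Selmer structure, with $\cL_v=0$ at infinite places.

First, let $X$ be an $L$-vector space with $H^0(X^*(1))=0$, and $Z^1_\cL(X)$ the space of Selmer cocycles. Then
\begin{equation}\label{GW}
\dim Z^1_\cL(X)-h^1_{\cL^\perp}(X^*(1))=\dim X+\ind(X),\qquad
\ind(X):=\sum_{v\in S\cup Q\cup\infty}\bigl(\dim\cL_v-h^0(v,X)\bigr).
\end{equation}
The index is additive in short exact sequences, provided that submodules are given the inverse image structure and quotients the image structure.

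Second, consider a deformation over $A/J$, where $A$ is Artinian with residue field $k$ or $L$ and $\fm_AJ=0$. Let $X$ be the residual adjoint representation, and suppose given lifts to $A$ of the local restrictions. Then the obstruction to finding a global lift, differing from these by classes in $\cL_v\otimes J$, lies in
\begin{equation}\label{obs}
H^1_{\cL^\perp}(X^*(1))^*\otimes J.
\end{equation}
For finite $A$ this holds for each $N$. For residue field $L$, apply the finite case to the quotients of a sufficiently large $\cO$-order in $A$, and pass to the limit.

\subsection{A patching lemma}\label{s:patch}

Let $\Lambda=\cO[[\ZZ_p^\ell]]$ and $\cR=\Lambda[[Z_1,\dots,Z_t]]$. Suppose given $\cR$-modules $\cA_N$ which are finite free over quotients $\Lambda/J_N$, where the ideals $J_N$ tend to $0$. We do \emph{not} assume that their ranks are bounded. Let $I\subset\cR$ be the ideal of limits of sequences $(a_N)$ with $a_N\cA_N=0$.

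For a finite local $\cR$-algebra $B$, let $\cA(B)$ be the inverse limit over $j$ of the ultraproducts of the modules $\cA_N\otimes_\Lambda B/\fm_B^j$. Each ultraproduct is flat, hence free, over $B/\fm_B^j$. So $\cA(B)$ is the completion of a free $B$-module; it is flat, and equals $\cA(\cR)\otimes_\cR B$. The operators $D_i=Z_i\otimes1-1\otimes Z_i$ act on it. If $a_N\in\cR$ has limit $a$, then expanding $a_N\otimes1-1\otimes a_N$ in $\cR\widehat\otimes_\Lambda\cR$ gives
\begin{equation}\label{homotopy}
(a_N\otimes1)_N-1\otimes a=\textstyle\sum_i h_iD_i,
\end{equation}
with endomorphisms $h_i$ commuting with all the $D_j$.

An \emph{eigenvector} is an element of $\cA(B)$ killed by the $D_i$. By \eqref{homotopy}, this means that every sequence $(a_N)$ acts on it through its limit. We say that a prime $P$ of $\cR$ is \emph{supported} if $\cA(\cR/P)$ has a non-zero eigenvector. This may be tested over any finite extension of the fraction field.

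\begin{lemma}\label{patch}
Let $P$ be a supported prime.
\begin{enumerate}[(i)]
\item $P$ contains $I$, and every prime containing $P$ is supported.
\item Suppose $\dim\cR/P_0\le\ell+1$ for every prime $P_0$ with $I\subset P_0\subset P$. Then there is a supported prime $P_0\subset P$ with $\dim\cR/P_0=\ell+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be the Koszul complex of the $D_i$ on $\cA(\cR)$. It consists of flat $\cR$-modules in homological degrees $[0,t]$, and a prime $P'$ is supported if and only if $H_t(C\otimes\kappa(P'))\ne0$. By \eqref{homotopy}, $C\otimes\kappa(P')$ is acyclic unless $P'\supset I$.

For the rest of (i), we may assume that the larger prime $P'$ has height one over $P$. Localise the normalisation of $\cR/P$ at a prime above $P'$, obtaining a discrete valuation ring. A non-zero eigenvector has a non-zero coordinate, so it is divisible by only finitely many powers of the uniformiser. Divide by the largest such power and reduce.

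For (ii), choose $P_0\subset P$ minimal such that $C\otimes\kappa(P_0)$ is not acyclic. It contains $I$, so its height $h$ is at least $t$. By minimality and flatness, $C$ is acyclic after localising at any smaller prime. The homology of $C_{P_0}$ is therefore $P_0$-power torsion, and it is non-zero. Since $\cR_{P_0}$ is regular, taking local cohomology gives
\[ H_i(C_{P_0})\cong H_{i+h}(C\otimes\mathcal I), \]
where $\mathcal I$ is the injective hull of $\kappa(P_0)$. Hence $h=t$ and $H_t(C\otimes\mathcal I)\ne0$. The socle of this torsion module is $H_t(C\otimes\kappa(P_0))$, so $P_0$ is supported.
\end{proof}

\section{An ``Eisenstein point'' and a family through it}

We now assume the hypotheses of Theorem \ref{thmB}.

\subsection{Realising $U$ in an adjoint representation}

Let $E^+$ be the totally real abelian extension of $F_0$ cut out by $\nu$ and $\omega^2$. Choose two rational primes other than $p$, above which $F$, $\rho$ and $\mu$ are unramified. Let $K_0$ be an imaginary quadratic field ramified at the first but not the second. Let $K$ be an imaginary quadratic field ramified at the second, in which $p$ splits. Put $E=E^+K_0$, and let $\delta$ and $\eta$ be the quadratic characters of $E/E^+$ and $K/\QQ$.

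\begin{lemma}\label{V}
Let $\theta$ be a character of $\Gal(EK(\mu_p)/E^+)$. There is an algebraic character $\psi$ of $G_{EF}$ such that $V=\Ind_{EF}^E(\rho\otimes\psi)$, of dimension $d=2n_0$, has the following properties.
\begin{enumerate}[(i)]
\item At each embedding, its Hodge--Tate weights are a translate of those of $\Ind_F^{F_0}\rho$.
\item It is absolutely irreducible on $G_{EK(\mu_{p^\infty})}$.
\item It is attached to a regular algebraic, conjugate self-dual, cuspidal representation, and so extends to $\cG_d$.
\item The $G_{E^+}$-module $\ad V$ has $U\otimes\theta$ as a direct summand.
\end{enumerate}
\end{lemma}

\begin{proof}
The field $E_1=EF$ is biquadratic over $E^+$. Its quadratic subextensions are $E$, $E_1^+$ and a third field $E_2$, fixed by $\sigma$, $c$ and $\sigma c$ respectively. We identify algebraic Galois characters with characters of the id\`ele class groups $C_{E_i}$, so that transfer corresponds to restriction.

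As $\mu$ has constant sign, there is an algebraic $\psi_0$ with $\psi_0\psi_0^c=\eps^{1-d}\mu^{-1}$. Since $\nu$ and $\theta^2$ are trivial over $E^+$, the characters $\psi_0|_{C_{E_2}}$ and $\eps^{w+1-d}\theta$ of $C_{E_2}$ both restrict to $\eps^{2(w+1-d)}$ on $C_{E^+}$. Their ratio is thus a character of the compact group $C_{E_2}/C_{E^+}$. This group embeds in $C_{E_1}/C_{E_1^+}$, all of whose characters are algebraic. Extending the ratio, we obtain $\psi$ with
\[ \psi\psi^c=\eps^{1-d}\mu^{-1},\qquad \psi|_{C_{E_2}}=\eps^{w+1-d}\theta. \]
These equations show that the infinity type of $\psi$ is $\sigma$-invariant, which gives (i). For $W=\rho\otimes\psi$ they give $W^c\cong W^*\otimes\eps^{1-d}$ and $\As_{E_1/E_2}(W)\otimes\eps^{d-1}\cong U\otimes\theta$.

By the choice of $K_0$ and $K$, the field $EK(\mu_{p^\infty})$ does not contain $F$, and $W$ is absolutely irreducible over $E_1K(\mu_{p^\infty})$. If $W$ and $W^\sigma$ became isomorphic there, then $\Hom(W^\sigma,W)\cong U\otimes\theta$ would contain a character of $\Gal(E_1K(\mu_{p^\infty})/E_1)$. Being Hodge--Tate and of weight $0$, that character would have finite order. But $0$ is not a Hodge--Tate weight of $U$, by hypothesis (ii) of Theorem \ref{thmB}. This proves (ii).

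Part (iii) follows by soluble base change and automorphic induction \cite{AC}, together with \cite[Theorem 2.1.1]{BLGGT}. Finally, $\ad V\cong\As_{E/E^+}(V)\otimes\eps^{d-1}$, and
\[ \As_{E/E^+}(V)\cong\Ind_{E_1^+}^{E^+}\As_{E_1/E_1^+}(W)\oplus\Ind_{E_2}^{E^+}\As_{E_1/E_2}(W). \]
The second summand gives (iv).
\end{proof}

Thorne \cite[Theorem A]{Tho} proves that $\Hf(E^+,\ad V)=0$ for every $V$ as in (iii) which is irreducible over $E(\mu_{p^\infty})$. Taking $\theta=1$ proves Theorem \ref{thmB} for $m=0$.

From now on $m\ge1$, and we suppose for a contradiction that $y$ is a cocycle representing a non-zero class in $\Hf(F_0,U(-m))$. We take $\theta=\delta\eta\omega^m$, and put
\[ \chi=\eta\,\omega^m\eps^{-m}. \]
This is an odd character of $G_\QQ$, of weight $2m$, with reduction $\eta$. Fix also an algebraic character $\lambda$ of $G_E$ with $\lambda\lambda^c=\eps^{-d}\chi^{-1}$.

\subsection{A family of two-dimensional representations}\label{s:family}

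Let $\Omega$ be the Galois closure over $\QQ$ of the extension of $FK_0$ cut out by $\rho$, $\mu$, $\eps$ and $y$. It does not contain $K$. Let $S_0$ consist of $p$ and the primes ramified in $K$, and put $h=h^1(G_{\QQ,S_0},k(\eta\omega))$. Choose a real cyclic field $K_1$ of degree $2^a>\max(1,4dh)$, totally ramified at a prime above which $\Omega$, $K$ and $V$ are unramified.

\begin{proposition}\label{family}
There exist sets $Q^+,Q^-$ of at most $h$ ultraprimes each, a power series ring $B_0$ over $\cO$, and a lift $\tau:\Gamma_\QQ\to\GL_2(B_0)$ of $\eta\oplus1$, of determinant $\chi$ and unramified outside $S_0\cup Q^+\cup Q^-$, such that:
\begin{enumerate}[(a)]
\item Each $q\in Q^\pm$ has norm $\pm1$ and is inert in $K$ and $K_1$, and $\phi_q^2$ is trivial on $\Omega$. If $q\in Q^-$ then $\tau(\phi_q)^2=1$. If $q\in Q^+$ then $\tau(\phi_q)$ and $\tau(\sigma_q)$ are simultaneously diagonalisable.
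\item At every $\Qpb$-point, $\tau$ is potentially crystalline at $p$ and potentially unramified at the other primes of $S_0$, with the same Hodge--Tate weights and inertial types as $\chi\oplus1$.
\item Among the $\cO$-points of $\tau$ are a representation $\tau_{\mathrm{CM}}$ induced from an algebraic character of $G_K$, and a representation $\left(\begin{smallmatrix}\chi&y'\\0&1\end{smallmatrix}\right)$ which is non-split over $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Choice of $Q^-$.} Let $0\ne\kappa\in H^1(G_{\QQ,S_0},k(\eta\omega))$. The group $\Gal(\Omega KK_1/\QQ)$ has a central element acting as $-1$ on the coefficients, so $\kappa$ is non-zero on $G_{\Omega KK_1}$. We can therefore find $\phi$ which acts as $c$ on $\Omega K$, generates $\Gal(K_1/\QQ)$, and has $\kappa(\phi)\ne0$. Note that $\eta\omega(\phi)=1$. By Lemma \ref{cheb}, there is a set $Q^-$ of at most $h$ ultraprimes with Frobenius elements of this kind, such that
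\begin{equation}\label{inj}
H^1(G_{\QQ,S_0},k(\eta\omega))\hookrightarrow\textstyle\bigoplus_{q\in Q^-}H^1(q,k(\eta\omega)).
\end{equation}

\emph{Local conditions.} Let $e_1,e_2$ be the standard basis of $\eta\oplus1$. We consider lifts of determinant $\chi$ with the following local conditions, each of which is formally smooth.
\begin{itemize}
\item At $p$ the residual representation is trivial. We add to the data a $G_{\QQ_p}$-stable line lifting $k(e_1+e_2)$, on which inertia acts trivially. This is unobstructed since $H^2(\QQ_p,k)=0$.
\item At primes ramified in $K$, inertia acts through a group of order $2$.
\item At $q\in Q^-$, the trace of $\Phi_q$ is $0$. After conjugating $\Phi_q$ to $\mathrm{diag}(-1,1)$, the relation says that $\Sigma_q\in\mathrm{SL}_2$ has equal diagonal entries. The tangent space is the off-diagonal part of $H^1$.
\item At $q\in Q^+$, which will have norm $1$ and be inert in $K$, there is no condition. Here $\Sigma_q$ commutes with $\Phi_q$, whose residual eigenvalues are distinct.
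\end{itemize}

\emph{Choice of $Q^+$.} Start with $Q^+$ empty. The dual Selmer group has coefficients $k(\omega)\oplus k(\eta\omega)^2$. The off-diagonal components of a class in it vanish locally at $Q^-$, and so vanish by \eqref{inj}. The diagonal component $\kappa$ is a Kummer class.

The tangent space at $p$ contains the unramified class with value $\left(\begin{smallmatrix}1&-1\\1&-1\end{smallmatrix}\right)$, whose diagonal part is non-zero. So $\kappa$ has trivial valuation at $p$, and lies in the span of the Kummer classes of the primes in $Q^-$. If $\kappa\ne0$, it is non-zero on $\sigma_q$ for some $q\in Q^-$, and $\sigma_q$ acts trivially on $\overline\QQ$. Hence there is $\phi\in\Gamma_\QQ$ which is trivial on $\Omega$, non-trivial on $K$, a generator on $K_1$, and has $\kappa(\phi)\ne0$. At most $h$ such ultraprimes kill the dual Selmer group. By \eqref{obs}, the universal ring $B_0$ is then a power series ring.

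Part (a) holds by construction. For (b), note that at $p$ each point is an extension of $\chi u^{-1}$ by an unramified character $u$. The character $u^2\chi^{-1}$ has positive Hodge--Tate weight, and differs from $\eps$ on inertia, so all of its $H^1$ is $\Hf$.

\emph{The two points.} By class field theory, $G_K$ has a pro-$p$ character which is unramified outside one prime above $p$, and equals $\omega^m\eps^{-m}$ on inertia there. Its transfer to $G_\QQ$ is $\omega^m\eps^{-m}$, so its induction $\tau_{\mathrm{CM}}$ has determinant $\chi$. In a suitable basis, $\tau_{\mathrm{CM}}$ lifts $\eta\oplus1$ and its $G_K$-eigenvectors are $e_1\pm e_2$, the first being unramified at $p$. It satisfies all the local conditions.

The group at each $q\in Q^-$ acts trivially on $(L/\cO)(\chi^{-1}\eps)$. So \eqref{inj} shows that no non-zero class with these coefficients vanishes locally at $Q^-$. By Poitou--Tate duality, $H^1(\cO(\chi))$, with ramification in $S_0\cup Q^-$, surjects onto $H^1(\QQ_p,\cO(\chi))$. Choose a cocycle restricting to $(1-\chi)/\varpi$, and let $y'$ be $\varpi$ times it. Then $\left(\begin{smallmatrix}\chi&y'\\0&1\end{smallmatrix}\right)$ fixes $e_1+e_2$ on $G_{\QQ_p}$, and satisfies the local conditions. If $y'$ were a coboundary over $L$, restriction to $G_{\QQ_p}$ would force $y'=1-\chi$. Then $y'(c)=2$, which is not divisible by $\varpi$.
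\end{proof}

\subsection{The Eisenstein point}

We replace $E^+$ by a soluble totally real extension containing $K_1$, and $E$ by $E^+K_0$. Using \cite[Lemma 4.1.2]{CHT}, we arrange that $E/E^+$ is unramified at all finite places, and that there is a finite set $S$ of places of $E^+$, all split in $E$, containing those above $p$ and those where $V$, $\lambda$, $\eta$ or $y$ ramifies. We can do this without changing the image of $(V,\eps,\eta)$, because that image has open Frattini subgroup.

Put $\Gamma=\Gamma_{E^+}$, and let $H\subset\Gamma$ be the subgroup fixing $E(\mu_{p^\infty})$. Let $Q_0$ be the set of ultraprimes of $E^+$ above $Q^+\cup Q^-$. Their residue degrees are divisible by $2^a$, so
\begin{equation}\label{few}
d^2|Q_0|\le\tfrac12 d\,[E^+:\QQ].
\end{equation}
For $q\in Q_0$, the element $\phi_q$ acts trivially on $\Omega$. Hence $q$ splits in $E$ and has norm $1$, the matrix $V(\phi_q)$ is semisimple, and $y(\phi_q)=y(\sigma_q)=0$.

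Let $n=2d$. If $\tau'$ is a two-dimensional representation of $\Gamma$ with determinant $\chi$, then $V\otimes\lambda\otimes\tau'$ extends to a homomorphism $r(\tau'):\Gamma\to\cG_n$. Its pairing is the product of the pairing on $V$ and the symmetric pairing $\det(\,\cdot\,,\tau'(c)\,\cdot\,)$. Our Eisenstein point is
\[ x=r(\chi\oplus1). \]
By the hypothesis on $m$, it has distinct Hodge--Tate weights at each embedding. By Lemma \ref{V}(ii), its restriction to $H$ is a sum of two non-isomorphic, absolutely irreducible representations.

The adjoint representation of $x$ decomposes into upper, diagonal and lower blocks $\fg_+\oplus\fg_0\oplus\fg_-$, of weights $2m$, $0$ and $-2m$. The off-diagonal elementary $2\times2$ matrices are self-adjoint for the pairing above, so
\[ \fg_\pm\cong\ad V\otimes\delta\chi^{\pm1}. \]
Thus $\fg_+$ has $U(-m)$ as a direct summand. It also has $\chi$ as a direct summand, coming from the scalars. For a cocycle $b$ with values in $\fg_+$ we put $x_b=(1+b)x$. In particular we have two non-split extensions $x_y$ and $x_{y'}$, and the second is a point of the family $r(\tau)$.

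The point $r(\tau_{\mathrm{CM}})$ of this family is induced from $EK$. Its two summands over $EK(\mu_{p^\infty})$ are irreducible, and have different determinants, so it is absolutely irreducible on $H$. By automorphic induction it is attached to a regular algebraic, conjugate self-dual, cuspidal representation.

\section{Spaces of Galois representations}

\subsection{Local conditions}\label{s:local}

Fix a lattice in $V$ on which the extension to $\cG_d$ is integral, and let $\bar x$ be the resulting reduction of $x$. For $v\in S$, we identify the decomposition group at $v$ with that at a place of $E$ above it.

Inside the generic fibre of the local lifting ring of $\bar x$, let $X_v$ be the following locally closed subscheme. If $v\mid p$, we require the lift to be de Rham with the Hodge--Tate weights of $x$. For all $v\in S$, we require its Weil--Deligne representation to be isomorphic to that of $x$ as a module for inertia and the monodromy operator.

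The scheme $X_v$ is regular, and its tangent cocycles are those with class in $\Hf$. Indeed, the space of lifts (de Rham lifts, if $v\mid p$) is formally smooth over that of Weil--Deligne representations; see \cite[\S 3]{Kis} for $v\mid p$. Once inertia and monodromy are fixed, Frobenius ranges over a torsor for their centraliser, which is smooth and connected.

A point of $X_v$ is \emph{generic} if its Weil--Deligne representation has no non-zero map to its Tate twist. Generic points form an open subset, which is dense, as one sees by twisting the indecomposable summands by unramified characters. Pure points are generic. At a generic point, $\Hf$ equals $H^1$ if $v\nmid p$, and $H^1_{\mathrm g}$ if $v\mid p$ (cf.~\cite[\S 1]{All}). So there $X_v$ contains every deformation, respectively every de Rham deformation.

\begin{definition}
A \emph{level} is a pair $(Q,T)$. Here $Q$ is $\emptyset$ or $Q_0$, and $T$ is a finite set of ultraprimes of norm $1$, split in $E$ and not in $Q_0$, each equipped with a decomposition $n=\sum_i n_{q,i}$.

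Let $R$ be the universal ring for lifts $r$ of $\bar x$ unramified outside $S\cup Q\cup T$. Let $Y_{Q,T}$ be the scheme of finite type over $R[1/p]$ classifying such $r$ which lie in $X_v$ for $v\in S$, together with the following data for each $q\in T$:
\begin{itemize}
\item a factorisation $\det(X-\Phi_q)=\prod_iP_{q,i}$ into pairwise coprime monic polynomials of degrees $n_{q,i}$;
\item scalars $t_{q,i}$ such that $\Sigma_q$ acts as $t_{q,i}$ on $\ker P_{q,i}(\Phi_q)$.
\end{itemize}
\end{definition}

No condition is imposed at $Q$. The ring $R$ is Noetherian by \S\ref{s:PT}, and $Y_{Q,T}$ is Jacobson. Its closed points have residue fields finite over $L$, and their completed local rings classify deformations over Artinian $L$-algebras.

If $T\subset T'$, the closed subscheme of $Y_{Q,T'}$ where the new $t_{q,i}$ equal $1$ is \'etale over $Y_{Q,T}$. We call its points above $\xi$ the \emph{stabilisations} of $\xi$. If $\xi$ specialises to $z$, then every stabilisation of $z$ is a specialisation of a stabilisation of $\xi$.

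At a closed point we write $\fg=\ad r$, and define a Selmer structure $\cL$ on $\fg$. It is $\Hf$ at $S$, and $0$ at $Q$. At $q\in T$ it is spanned by the unramified classes and the classes $\phi_q\mapsto0$, $\sigma_q\mapsto e_i$, where $e_i$ is the projector onto $\ker P_{q,i}(\Phi_q)$. This is the tangent space of the local condition at $q$, which is smooth. Its contribution to $\ind(\fg)$ is the number of blocks.

\subsection{Taylor--Wiles primes}

A point is \emph{$H$-irreducible} if $r|_H$ is absolutely irreducible; this is an open condition. If $r=x_b$, the block upper triangular matrices form a submodule $\fp\subset\fg$. By the \emph{spectral projectors} of a matrix we mean the projectors onto its generalised eigenspaces.

\begin{lemma}\label{TW}
Let $z$ be a closed point of $Y_{Q,T}$. Suppose that either
\begin{enumerate}[(a)]
\item $z$ is $H$-irreducible, and $\fa=\fg$; or
\item $r=x_b$ with $b$ not a coboundary, and $\fa=\fp$.
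\end{enumerate}
Then $H^0(\fa^*(1))=0$, and the spectral projectors of the elements of $r(H)$ span $\fa$. For every non-zero $\kappa\in H^1(\fa^*(1))$, there are $\phi\in H$ and a spectral projector $e$ of $r(\phi)$ with $\langle\kappa(\phi),e\rangle\ne0$.
\end{lemma}

\begin{proof}
We use the following fact. Suppose a compact $p$-adic Lie group has a faithful semisimple representation. Then its Lie algebra is reductive, so its $H^1$ vanishes on every semisimple module which has no non-zero vector fixed by an open subgroup. Let $\Gamma_r\subset H$ be the kernel of $(r,\eps)$. We first prove the assertions about $H^0$ and the span, and that $H^1(\Gamma/\Gamma_r,\fa^*(1))=0$.

In case (a), the constituents of $r$ on a normal open subgroup are permuted transitively by conjugation. If one of them were the Tate twist of another, this finite set would be stable under Tate twist, which is absurd. So $\fg(1)$ has no vector fixed by an open subgroup, and the fact applies. The Zariski closure of $r(H)$ is reductive, so the semisimple elements of $r(H)$ are Zariski dense in it. Hence they span $\fg$, and so do their spectral projectors.

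In case (b), the fact shows that $b$ is non-zero on $\Gamma_x$. Thus $\mathcal N=b(\Gamma_x)\cong\Gamma_x/\Gamma_r$ is a non-zero $\Gamma$-stable subgroup of $\fg_+$. It has weight $2m$, whereas the constituents of $\fp^*(1)$ have weights $-2$ and $-2m-2$. So $H^0$ vanishes, and inflation--restriction gives $H^1(\Gamma/\Gamma_r,\fp^*(1))=0$.

The argument of case (a) shows that the span of the spectral projectors surjects onto $\fg_0$. It is stable under conjugation by $1+\mathcal N$, so it contains $[\mathcal N,\fg_0]$. It therefore contains every element of $\fg_+=\Hom(V\lambda,V\lambda\chi)$ vanishing on the common kernel of $\mathcal N$. That kernel is Galois-stable, hence zero, and so the span is $\fp$.

In both cases there is $\gamma\in\Gamma_r$ with $\kappa(\gamma)\ne0$. Choose $\phi\in H$ and a spectral projector $e$ of $r(\phi)$ with $\langle\kappa(\gamma),e\rangle\ne0$. One of $\phi$ and $\gamma\phi$ has the required property.
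\end{proof}

\begin{corollary}\label{kill}
In the situation of Lemma \ref{TW}, take any Selmer structure on $\fa$. There is a stabilisation of $z$ at which the dual Selmer group vanishes, the conditions at the new ultraprimes being the inverse images of $\cL_q$.
\end{corollary}

\begin{proof}
Given $\kappa\ne0$ in the dual Selmer group, use Lemma \ref{cheb} to add an ultraprime with Frobenius $\phi$. Factor its characteristic polynomial according to the distinct eigenvalues. The new dual Selmer group is contained in the old one. It does not contain $\kappa$, whose local pairing with the class $\sigma_q\mapsto e$ is a non-zero multiple of $\langle\kappa(\phi),e\rangle$. Now repeat.
\end{proof}

We call an $H$-irreducible closed point \emph{unobstructed} if the dual Selmer group of $\fg$ vanishes even after $\cL_v$ is replaced by $0$ for $v\in S$. Every $H$-irreducible closed point has an unobstructed stabilisation. At such a point, \eqref{obs} shows that the global deformation space, with frames at $S\cup Q$, is formally smooth over the product of the local ones.

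\subsection{The irreducible locus near an extension}

We now impose smooth conditions at $Q_0$. Let $D_q=\{1\}\times\GL_2$ if $q$ lies above $Q^-$, and let $D_q$ be the variety of pairs of invertible diagonal $2\times2$ matrices if $q$ lies above $Q^+$. Put $D=\prod_{q\in Q_0}D_q$.

\begin{definition}
Let $X_T$ classify points of $Y_{Q_0,T}$ together with $g_q\in\GL_n$ and $(\alpha_q,\beta_q)\in D_q$, for $q\in Q_0$, such that
\[ g_q^{-1}\Phi_qg_q=(V\otimes\lambda)(\phi_q)\otimes\alpha_q,\qquad g_q^{-1}\Sigma_qg_q=1\otimes\beta_q. \]
\end{definition}

We apply the terminology for $Y_{Q_0,T}$ to $X_T$ as well.

\begin{proposition}\label{connected}
Let $z\in X_T$ be a stabilisation of a closed point of $X_\emptyset$ with representation $x_b$, where $b$ is not a coboundary. Suppose that $H^1_{\cL^\perp}(\fp^*(1))=0$. Then the $H$-irreducible locus in $\Spec\widehat\cO_{X_T,z}$ is dense and connected. It is also dense in the completion at $z$ of the fibre of $X_T\to D$.
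\end{proposition}

\begin{proof}
\emph{A presentation.} We have $H^0(\fg(1))=0$, since $\fg_\pm^H=0$ and $\fg_0(1)$ has weight $-2$. Put $f=\sum_{q\in Q_0}h^0(q,\fg)$. The tangent space of the fibre over $D$ has dimension $a_1=\dim Z^1_\cL(\fg)+f$. By \eqref{obs}, the ring $\widehat\cO=\widehat\cO_{X_T,z}$ is a quotient of a power series ring in $a_1$ variables over $\widehat\cO_D$ by $a_2=h^1_{\cL^\perp}(\fg(1))$ relations. By \eqref{GW},
\[ a_1-a_2=n^2+f+\ind(\fg). \]

\emph{The reducible locus.} By Lemma \ref{TW}, the $\widehat\cO$-span of $r(H)$ has image $\fp$ modulo the maximal ideal. Lift a block idempotent to this span, and conjugate it to standard form. By Nakayama's lemma, the span then consists of all matrices whose lower left block has entries in a certain proper ideal $\mathfrak c$. The reducible locus is $\Spec\widehat\cO/\mathfrak c$.

A tangent vector killing $\mathfrak c$ has trivial class in $H^1(H,\fg/\fp)$. Since $(\fg/\fp)^H=0$, its class in $H^1(\fg/\fp)$ is trivial too. Its cocycle thus lies in the sum of $Z^1_\cL(\fp)$ and the coboundaries, a space of dimension at most $\dim Z^1_\cL(\fp)+d^2=n^2+\ind(\fp)$. So the fibre of the reducible locus over $D$ has dimension at most
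\[ n^2+f+\ind(\fp)=a_1-a_2-\ind(\fg/\fp). \]

\emph{The index of $\fg/\fp\cong\fg_-$.} For $v\in S$, the definition of $X_v$ shows that $\fg\to\fg_-$ splits as a map of modules for inertia and monodromy. The image of $\cL_v$ is therefore $\Hf(v,\fg_-)$. So places $v\nmid p$ contribute $0$, and those above $p$ contribute the number of positive Hodge--Tate weights. At each embedding, the weights are $w_i-w_j+m$, where the $w_i$ are the weights of $V$. At least $d(d+1)/2$ of these are positive.

Each real place contributes $-d(d-1)/2$. Each $q\in T$ contributes at least $0$, and each $q\in Q_0$ at least $-d^2$. By \eqref{few},
\[ \ind(\fg/\fp)\ge d\,[E^+:\QQ]-d^2|Q_0|\ge2. \]

\emph{Conclusion.} Every component of $\Spec\widehat\cO$ has dimension at least $\dim D+a_1-a_2$, and the reducible locus has dimension at most $\dim D+a_1-a_2-2$. This gives density, and the same count applies to the fibre. Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2} says that a complete regular local scheme of dimension $i$, cut by $j$ equations, remains connected on removing a closed subset of dimension less than $i-j-1$. This gives connectedness.
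\end{proof}

\section{Automorphic points}

\subsection{Algebraic modular forms}\label{s:forms}

Let $G$ be the unitary group in $n$ variables for $E/E^+$ which is compact at infinity and quasi-split at all finite places. We consider forms of the weight corresponding to the Hodge--Tate weights of $x$. We use the following consequences of base change \cite[Corollaire 5.3, Th\'eor\`eme 5.4]{Lab}, the classification of the discrete spectrum of $\GL_n$, and local--global compatibility \cite[Theorem 2.1.1]{BLGGT}, \cite{Car}.
\begin{itemize}
\item Each automorphic representation $\Pi$ of this weight has a semisimple Galois representation $r_\Pi$ of $G_E$, with $r_\Pi^c\cong r_\Pi^*\otimes\eps^{1-n}$. It is unramified outside $p$ wherever $\Pi$ is, de Rham with the Hodge--Tate weights of $x$, and compatible with the local Langlands correspondence at all split places.
\item We have $r_\Pi\cong\bigoplus_i r_i\otimes(1\oplus\eps^{-1}\oplus\dots\oplus\eps^{1-b_i})$, with $r_i$ pure of weight $n-b_i$.
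\item The representation $r(\tau_{\mathrm{CM}})$ is $r_\Pi$ for some $\Pi$ unramified outside $S$.
\end{itemize}

\begin{lemma}\label{impure}
The representation $x$ is not of the form $r_\Pi$.
\end{lemma}

\begin{proof}
Since $x|_H$ is multiplicity-free, all the $b_i$ would be $1$, so $x$ would be pure. But the weights of its two summands differ by $2m$.
\end{proof}

Fix a sufficiently small compact open subgroup, hyperspecial outside $S$, at which $r(\tau_{\mathrm{CM}})$ occurs. Given a level $(Q,T)$, equip each $q\in Q$ with the decomposition $n=1+\dots+1$. At $q_N$, for $q\in Q\cup T$, take the standard parahoric subgroup for the decomposition. Then pass to the kernel of the map given by the determinants of the diagonal blocks, with values in the maximal $p$-quotient of the units of the residue field.

Let $\ell$ be the total number of blocks. The diamond operators $t_{q,i}$ make the $\cO$-valued forms of this level into a module over $\Lambda=\cO[[\ZZ_p^\ell]]$. It is free over the group ring of the diamond operators, and its coinvariants are the forms of parahoric level \cite[Lemma 3.3.1]{CHT}. The kernels of the maps from $\Lambda$ to these group rings tend to $0$, since each $q$ has norm $1$.

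The invariants of $\Pi_{q_N}$ under our subgroup map isomorphically to the corresponding invariants in its Jacquet module. The Hecke operators of the Levi subgroup act integrally, compatibly with this isomorphism (cf.~\cite[\S 3]{Tho}). Let $P_{q,i}$ be the Hecke polynomial of the $i$-th block, normalised to match $\phi_q$, and normalise $t_{q,i}$ to match $\sigma_q$.

\begin{lemma}\label{identities}
Put $\Delta_q=\prod_{i\ne j}\Res\bigl(P_{q,i}(X),P_{q,j}(\mathrm{Nm}(q_N)X)\bigr)$. At every system of eigenvalues we have
\[
\det(X-\Phi_q)=\prod_iP_{q,i},\qquad\det(X-\Sigma_q)=\prod_i(X-t_{q,i})^{n_{q,i}},\qquad
\Delta_q\cdot(\Sigma_q-t_{q,i})\prod_{j\ne i}P_{q,j}(\Phi_q)=0.
\]
\end{lemma}

\begin{proof}
The first two identities describe the cuspidal support of $\Pi_{q_N}$. For the third, write $\Pi_{q_N}$ as a quotient of its standard module, a product of twisted Steinberg representations attached to segments. By the geometric lemma, a piece of the Jacquet module has the required invariants only if each segment has at most one entry in each block. So a segment of length greater than one forces $\Delta_q=0$.

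If there is no such segment, the monodromy operator vanishes, and $\Sigma_q$ is semisimple and commutes with $\Phi_q$. On its eigenspace for an eigenvalue other than $t_{q,i}$, the characteristic polynomial of $\Phi_q$ divides $\prod_{j\ne i}P_{q,j}$.
\end{proof}

\subsection{Definition of automorphy}\label{s:aut}

Let $\cA_N$ be the localisation of this space of forms at $\bar x$ and at a choice of residual factorisations $P_{q,i}\bmod\varpi$. Let $G_N$ be the Galois group over $E^+$ of the maximal pro-$p$ extension of $E(\bar x,\mu_p)$ unramified outside $S\cup Q_N\cup T_N$. By class field theory, the number of generators of $G_N$ is bounded.

Taking a free profinite product, we can therefore choose a topologically finitely generated group $\Gamma^\sharp$ with surjections to all the $G_N$. We arrange that the decomposition groups at $S$, and the elements $c,\phi_q,\sigma_q$, come from fixed subgroups and elements of $\Gamma^\sharp$. For most $N$ the pullback of $\bar x$ to $\Gamma^\sharp$ is the same. In the limit we get a map from $\Gamma^\sharp$ onto the quotient of $\Gamma$ through which our lifts factor.

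The pseudodeformation ring of $\bar x$, on the relevant subgroup $\Gamma^\sharp_E$ of index two, is Noetherian \cite{Che}. It acts on each $\cA_N$ through the unramified Hecke operators. We obtain a ring $\cR=\Lambda[[Z_1,\dots,Z_t]]$ as in \S\ref{s:patch}, whose variables are, up to constants, finitely many coefficients of characteristic polynomials which generate that ring, together with the coefficients of the $P_{q,i}$.

The local invariants at each $q_N$ have dimension at most $n!$. So the nilpotent elements of the image of $\cR$ in $\End(\cA_N)$ have bounded order. Consequently:
\begin{equation}\label{radical}
\text{if $a_N\in\cR$ vanishes at every system of eigenvalues in $\cA_N$, then $\lim a_N\in\sqrt I$.}
\end{equation}

Let $\xi$ be any point of $Y_{Q,T}$, not necessarily closed. Choose orderings of the eigenvalues of $\Phi_q$ and $\Sigma_q$, for $q\in Q$. All these data lie in a domain finite over a quotient of $R$. They determine residual factorisations, and a continuous homomorphism from $\cR$ to that domain. Let $P_\xi$ be its kernel.

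\begin{definition}
The point $\xi$ is \emph{automorphic} (of level $(Q,T)$) if $P_\xi$ is supported for some choice of the orderings.
\end{definition}

By \eqref{homotopy}, this does not depend on $\Gamma^\sharp$ or on the presentation of $\cR$. By Lemma \ref{patch}(i), \emph{every specialisation of an automorphic point is automorphic}. At level $(\emptyset,\emptyset)$ the module $\cA_N$ does not depend on $N$, so a closed point is automorphic exactly when its semisimplification comes from a classical eigenform of our fixed level.

\begin{proposition}\label{level}\
\begin{enumerate}[(i)]
\item If $\xi'$ is a stabilisation of $\xi$, then $\xi'$ is automorphic if and only if $\xi$ is.
\item Let $\xi\in Y_{\emptyset,T}$. If $\xi$ is automorphic of level $(\emptyset,T)$, it is automorphic of level $(Q_0,T)$. The converse holds if each $\Phi_q$, for $q\in Q_0$, has distinct eigenvalues at $\xi$.
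\end{enumerate}
\end{proposition}

\begin{proof}
We add or remove one ultraprime $q$ at a time. At $q$, all the $t_{q,i}$ are $1$. Let $B$ be a domain finite over $\cR/P_\xi$ and containing the eigenvalues of $\Phi_q$. Form the analogue of $\cA(B)\otimes\operatorname{Frac}B$ with Iwahori level at $q$, without localising at operators at $q$. Let $\mathcal V$ be its eigenspace for all the other operators, with eigenvalues given by $\xi$.

Since $\mathrm{Nm}(q_N)\to1$, the Bernstein presentation shows that the Iwahori--Hecke algebras act on $\mathcal V$ through the group $\ZZ^n\rtimes S_n$. Let $S'=\prod_iS_{n_{q,i}}$. The trace maps to parahoric and hyperspecial level tend to the sums over $S'$ and $S_n$. So the eigenspaces at these levels are $\mathcal V^{S'}$ and $\mathcal V^{S_n}$.

Symmetric polynomials in the generators of $\ZZ^n$ act through the coefficients of $\det(X-\Phi_q)$. Thus $\mathcal V$ is a direct sum of generalised eigenspaces for $\ZZ^n$, indexed by the orderings of the eigenvalues and permuted transitively by $S_n$. In particular, if $\mathcal V\ne0$ then it contains an eigenvector for $\ZZ^n$. This gives the first assertion of (ii).

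Now suppose the $P_{q,i}$ are pairwise coprime. Let $\mathcal V_0$ be the sum of the generalised eigenspaces belonging to this factorisation. Then $\mathcal V=\Ind_{S'}^{S_n}\mathcal V_0$, so $\mathcal V^{S_n}\cong\mathcal V_0^{S'}$. The latter space is non-zero exactly when it contains an eigenvector for the coefficients of the $P_{q,i}$. This proves the remaining assertions.
\end{proof}

\subsection{Propagation}

\begin{definition}
A closed point of $Y_{Q_0,T}$ or $X_T$ is \emph{good} if it is $H$-irreducible, generic at each $v\in S$, and $\Phi_q,\Sigma_q$ are semisimple for each $q\in Q_0$.
\end{definition}

\begin{proposition}\label{propagate}
If $z\in Y_{Q_0,T}$ is good and automorphic, then every point specialising to $z$ is automorphic.
\end{proposition}

\begin{proof}
By Proposition \ref{level}(i), we may replace $z$ by an unobstructed stabilisation. We also assume that $z$ and its orderings are defined over $L$.

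\emph{The Galois side.} At $q\in Q_0$ the local deformations are commuting pairs. As the pair at $z$ is semisimple, its deformation ring is a power series ring over the completion at $0$ of the commuting scheme of its centraliser $\prod\mathfrak{gl}_{a_i}$. That scheme is an irreducible cone of dimension $\sum(a_i^2+a_i)$ \cite{Ric}. The completion of a graded domain at its vertex is a domain. So the local deformation spaces are irreducible of dimension $n^2+n$, and their product is irreducible for the same reason.

Since the Hodge--Tate weights are distinct, the contributions to $\ind(\fg)$ from $p$ and $\infty$ cancel. By \eqref{GW}, the completion of $Y_{Q_0,T}$ at $z$, with frames at $Q_0$, is formally smooth over this product, of relative dimension $n^2$ plus the number of blocks at $T$. As $H^0(\fg)=0$, we may remove all the frames, which lowers the dimension by $n^2(1+|Q_0|)$. The unframed deformation ring $\widehat R$ therefore has irreducible spectrum, of dimension $\ell$.

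\emph{The automorphic side.} Let $\widehat A$ be the completed local ring of $\cR/\sqrt I$ at $P_z$. Since $z$ is absolutely irreducible, the pseudocharacter over $\widehat A$ comes from a representation $r_A$ of $\Gamma_E^\sharp$, whose values span the matrix algebra \cite{Che}. An identity in $r_A$ can be checked by taking traces against all group elements. So by \eqref{radical}, limits of identities holding for the $r_\Pi$ hold for $r_A$.

An element of the kernel of the limit map is a limit of elements of the kernels of $\Gamma^\sharp\to G_N$. Hence $r_A$ is a representation of $\Gamma_E$ unramified outside $S\cup Q_0\cup T$. It is conjugate self-dual, so by Schur's lemma it extends to a $\cG_n$-valued deformation of $z$. It satisfies the limits of the identities in Lemma \ref{identities}. For $q\in T$ the limit of $\Delta_q$ is a unit at $z$, so these identities give the local condition at $q$.

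At $v\mid p$, the level is fixed, so all the $r_\Pi$ become semistable over one finite extension. Let $\mathcal B$ be the image of $\cR[[\Gamma_E^\sharp]]$ in the product of the matrix algebras of all the systems of eigenvalues. Over that extension, $\mathcal B$ is an inverse limit of lattices in semistable representations with bounded weights. By \eqref{radical}, for any Artinian quotient $A'$ of $\widehat A$, the image of $\cR[[\Gamma_E^\sharp]]$ in $M_n(A')$ is a quotient of $\mathcal B$. It is thus a lattice whose finite quotients are quotients of lattices in such representations. Liu's theorem \cite{Liu} says that a lattice with this property is semistable. So $r_A$ is de Rham, and by genericity it lies in $X_v$ for all $v\in S$.

We obtain a map $\widehat R\to\widehat A$. It is finite, since the only variables of $\cR$ not accounted for are the ordered eigenvalues at $Q_0$, which are integral over $\widehat R$ by Lemma \ref{identities}.

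\emph{Conclusion.} We have $\dim\widehat A\le\ell$. So Lemma \ref{patch}(ii) gives a supported prime $P_0\subset P_z$ with $\dim\widehat A/P_0\widehat A=\ell$. The finite map $\Spec\widehat A/P_0\widehat A\to\Spec\widehat R$ is then surjective. Hence any $\xi$ specialising to $z$ has orderings for which $P_\xi\supset P_0$, and Lemma \ref{patch}(i) applies.
\end{proof}

\section{Vanishing of the Selmer group}

\subsection{Passing between components}

Two components of $X_T$ need not meet at a good point. We deal with this by allowing more Taylor--Wiles primes.

A \emph{good family} is an irreducible closed subset of some $X_T$ in which good points are dense. The closure of a stabilisation of its generic point is again a good family, since \'etale maps are open. If $z\in X_T$ is unobstructed, then $X_T$ is regular at $z$, and the component through $z$ is a good family. Indeed, generic points are open and dense in each $X_v$, and semisimple pairs contain a dense open subset of $D$.

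\begin{definition}
An $H$-irreducible point of $X_T$ is \emph{covered} if some stabilisation of it lies on a good family whose generic point is automorphic.
\end{definition}

By Proposition \ref{level}(i), covered points are automorphic, and their stabilisations at new ultraprimes are covered.

\begin{lemma}\label{covered}
If one point of a connected component of the $H$-irreducible locus of $X_T$ is covered, then all its points are.
\end{lemma}

\begin{proof}
Let $\xi$ specialise to an $H$-irreducible closed point $z$. It suffices to prove that $\xi$ is covered if and only if $z$ is.

Suppose that $z$ is covered, by a family $Z'$ containing a stabilisation $z'$. Take an unobstructed stabilisation of $z'$, and let $Z''$ be the unique component through it. This is a good family, and it contains stabilisations of $\xi$ and of the generic point of $Z'$. In particular it contains a good automorphic point. By Proposition \ref{propagate} its generic point is automorphic, so $\xi$ is covered.

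Conversely, suppose that $\xi$ is covered. The same family then covers a dense open subset of the closure of $\xi$. Take an unobstructed stabilisation of $z$, using new ultraprimes, and let $Z''$ be the component through it. It contains a stabilisation of $\xi$, and hence a stabilisation of a closed point of that open subset. This point is covered. By the previous paragraph the generic point of $Z''$ is covered, hence automorphic. So $Z''$ covers $z$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thmB}]
We derive a contradiction from the existence of $y$.

\emph{Step 1: two families in $X_\emptyset$.} By Proposition \ref{family}, $r(\tau)$ defines a morphism $\Spec B_0[1/p]\to X_\emptyset$. Here we take $g_q=1$ above $Q^-$. Above $Q^+$ we use the unique matrix congruent to $1$, with diagonal entries $1$, which diagonalises the restriction of $\tau$ to the local group over $\QQ$. Let $\xi_1$ be the image of the generic point.

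This family contains $r(\tau_{\mathrm{CM}})$, which is good, and is automorphic by \S\ref{s:forms} and Proposition \ref{level}(ii). By Proposition \ref{propagate}, the component through an unobstructed stabilisation covers it. So $\xi_1$ is covered, by Lemma \ref{covered}.

Scale $y$ so that it is divisible by $\varpi$. Consider the representation $x_b$ over $\cO[[u,u']]$, where
\[ b=\varpi^{-1}(uy+u'y'). \]
Both $y$ and $y'$ lie in $\Hf$ at each $v\in S$, and $y$ vanishes on the local groups at $Q_0$. With the same recipe for the $g_q$, we obtain an irreducible family $\mathcal P$ in $X_\emptyset$. It contains points $z_y$ and $z_{y'}$ with representations $x_y$ and $x_{y'}$, and $z_{y'}$ is a specialisation of $\xi_1$.

\emph{Step 2: from $z_{y'}$ to $z_y$.} Apply Corollary \ref{kill}, with $\fa=\fp$, at both points, and let $T$ be the union of the resulting sets. Characteristic polynomials are constant on $\mathcal P$, so the whole family lifts to $X_T$. We keep the same notation for the lifted points, and replace $\xi_1$ by a stabilisation specialising to $z_{y'}$. Proposition \ref{connected} applies at both $z_y$ and $z_{y'}$.

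Let $\xi_2$ be the generic point of a component of $X_T$ containing $\mathcal P$. Let $\xi_3$ be the generic point of a component through $z_y$ of the fibre of $X_T\to D$. Both are $H$-irreducible, by the density statements. Connectedness at $z_{y'}$ puts $\xi_1$ and $\xi_2$ in the same connected component of the $H$-irreducible locus. Connectedness at $z_y$ does the same for $\xi_2$ and $\xi_3$. Hence $\xi_3$ is covered.

\emph{Step 3: removing $Q_0$.} On the fibre through $z_y$, we have $\Sigma_q=1$ and $\Phi_q$ is semisimple for all $q\in Q_0$. Choose an $H$-irreducible closed specialisation of $\xi_3$, and an unobstructed stabilisation $z'\in X_{T'}$ of it. The fibre of $X_{T'}\to D$ is regular at $z'$, and its component $Z$ through $z'$ is a good family. By Lemma \ref{covered} the good points of $Z$ are covered, and hence automorphic of level $(Q_0,T')$.

The scheme $Y_{\emptyset,T'}$ is also regular at the image of $z'$. Let $\zeta$ be the generic point of its component there, which contains the image of $Z$. By Proposition \ref{propagate}, $\zeta$ is automorphic of level $(Q_0,T')$. Since $z'$ is unobstructed, this component realises all unramified deformations at $Q_0$. So each $\Phi_q$, for $q\in Q_0$, has distinct eigenvalues at $\zeta$. By Proposition \ref{level}(ii), $\zeta$ is automorphic of level $(\emptyset,T')$.

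\emph{Step 4: removing the other ultraprimes.} The family $Z$ contains a stabilisation of $\xi_3$, whose image is a specialisation of $\zeta$. By Proposition \ref{level}(i), $\xi_3$ is automorphic of level $(\emptyset,T)$. So is its specialisation $z_y$. Applying Proposition \ref{level}(i) again, $x_y$ is automorphic of level $(\emptyset,\emptyset)$. Thus $x$ comes from a classical eigenform on $G$, contradicting Lemma \ref{impure}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Put $s_0=(k_1+k_2)/2+1$, so that $U=M(s_0)$. Since $\cF$ is not CM, the Zariski closure of the image of $\rho$ contains $\mathrm{SL}_2$. So $\rho$ remains irreducible over any abelian extension, and hypothesis (i) of Theorem \ref{thmB} holds. Up to translation, the Hodge--Tate weights of $\Ind_F^\QQ\rho$ are
\[ 0<\tfrac{k_1-k_2}{2}<s_0<k_1+1. \]
Their positive differences are exactly the numbers $s_0-s$ with $s\in\cE$. Applying Theorem \ref{thmB} to $\rho$ and to $\rho^*$, we find, for $s$ as in the statement,
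\[ \Hf(\QQ,M(s))=0\ \text{ if } s\le s_0,\qquad \Hf(\QQ,M^*(1-s))=0\ \text{ if } s\ge s_0+1. \]

Let $s\le s_0$. Neither $M(s)$ nor $M^*(1-s)$ has invariants, and complex conjugation has trace $0$ on $M$. So Poitou--Tate duality gives
\[ \dim\Hf(\QQ,M^*(1-s))=2-\dim\mathbf D_{\mathrm{dR}}(M(s))/\mathrm{Fil}^0. \]
The last term is the number of Hodge jumps less than $s$. This gives the stated dimensions.

The Asai lift of $\cF$ is cuspidal on $\GL_4$ \cite{Ram}, since $\cF$ is not CM and $k_1\ne k_2$. So $L(M,z)$ is entire, and is non-zero for $z\ge s_0+1$. Its functional equation relates $z$ to $2s_0+1-z$, with gamma factor $\Gamma_{\mathbf C}(z)\Gamma_{\mathbf C}(z-k_2-1)$. The order of vanishing at $s\le s_0$ is therefore the order of the pole of this factor, which agrees with the dimension just found.
\end{proof}

\section{An example}

Let $\cF$ be the level one form over $\QQ(\sqrt{13})$ computed in \cite[\S 6]{LSZ}, for which $(k_1,k_2)=(6,0)$ in our ordering. It is not CM, since it has level one and the field has narrow class number one. Theorem \ref{thmA} applies for every odd $p\ne13$, including the non-ordinary prime $p=3$ used there, with $\cE=\{0,1,\pm3\}$. It gives
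\[
\dim\Hf(\QQ,M^*(1-s))=
\begin{cases}
2&\text{if } s<0,\ s\ne-3,\\
0&\text{if } s\ge2,\ s\notin\{3,6,8,9,12\}.
\end{cases}
\]
The twist $s=1$, at which the regulator is evaluated numerically in \cite{LSZ}, lies in $\cE$, and our method does not decide it.

\end{document}
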